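\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Xst}{\mathfrak{X}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\reg}{reg}
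\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Torsion in the Hall algebra of a surface group]{Torsion in the cohomological Hall algebra of a surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Davison's cohomological Hall algebra of the character stacks of a genus $g$ surface with arbitrary coefficients. Over every field it is a cocommutative Hopf algebra. If $n!$ is invertible, its primitive part in rank $n$ is the cohomology of the twisted character stack, and this gives Davison's conjectural description of untwisted character stacks in terms of twisted ones. The condition on $n!$ is sharp for $g\geq 2$ and unnecessary for $g=1$: the integral Borel--Moore homology of the rank $n$ character stack has $p$-torsion if and only if $g\geq 2$ and $p\leq n$.
\end{abstract}
\maketitle

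\section{Introduction}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 1$, and consider the map
\[
\mu\colon \GL_n(\C)^{2g}\rightarrow\GL_n(\C),\qquad (A_1,B_1,\ldots,A_g,B_g)\mapsto\prod_{i=1}^g A_iB_iA_i^{-1}B_i^{-1}.
\]
Put $\zeta=\exp(2\pi\sqrt{-1}/n)$. The \textit{twisted character variety} $M^{\tw}_{g,n}=\mu^{-1}(\zeta)/\PGL_n(\C)$ is smooth, and nonabelian Hodge theory makes it diffeomorphic to a moduli space of stable $\GL_n$-Higgs bundles of degree one. The integral cohomology of this space is torsion-free, by a theorem of Groechenig and Shen \cite[Sec.6]{GS}. We compare it with the \textit{untwisted character stack} $\Mst_{g,n}=[\mu^{-1}(1)/\GL_n(\C)]$, which is singular for $n\geq 2$.
\smallbreak
For a coefficient ring $\Lambda$, set
\[
\HH_n^i(\Lambda)=\Ho^{\BM}_{2(g-1)n^2-i}(\Mst_{g,n},\Lambda),\qquad \HH(\Lambda)=\bigoplus_{n\geq 0}\HH_n(\Lambda).
\]
Define $\HH^{\tw}(\Lambda)=\bigoplus_{n\geq 1}\HH^{\tw}_n(\Lambda)$ in the same way from $M^{\tw}_{g,n}\times B\C^*$. We call $n$ the rank and $i$ the degree. For $\Lambda=\Q$ these are mixed Hodge structures, and in rank $n$ we twist them by $\Q((1-g)n^2)$. The main theorem of Davison's paper \cite[Thm.5.6]{D1} identifies $\HH(\Q)$ with a cohomological Hall algebra in the sense of Kontsevich and Soibelman \cite{KoS}, and so makes it a localized Hopf algebra. Guided by the point counts of Hausel and Rodriguez-Villegas \cite{HRV}, Davison conjectured \cite[Conj.1.1]{D1} that for $\Lambda=\Q$ there are isomorphisms of mixed Hodge structures
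\begin{equation}
\label{PBW}
\Sym\big(\HH^{\tw}(\Lambda)\big)_n\cong\HH_n(\Lambda).
\end{equation}
For us $\Sym$ always means the polynomial algebra on the even part tensored with the exterior algebra on the odd part.
\smallbreak
Much has since been proved with rational coefficients. Davison and Meinhardt \cite{DM} established a PBW theorem for symmetric quivers with potential, and Davison \cite{D4} treated genus one. For $g\geq 2$, the work of Davison, Hennecart and Schlegel Mejia \cite{DHS} and of Kinjo and Koseki \cite{KK} gives (\ref{PBW}) as graded $\Q$-vector spaces. That isomorphism passes through Higgs bundles and loses the Hodge structure; see the survey \cite{D5}. Hennecart and Jindal \cite{HJ} showed that $\HH(\Q)$ degenerates to the enveloping algebra of a current algebra. This theory rests on the decomposition theorem, which is unavailable in positive characteristic.
\smallbreak
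In this paper we determine exactly which coefficients are allowed in (\ref{PBW}). We first strengthen Davison's theorem as follows.
\begin{theorem}
\label{thmA}
Let $k$ be any field. The Hall product makes $\HH(k)$ a cocommutative Hopf algebra, without localization. If $n!\neq 0$ in $k$, the space $\Prim_n$ of primitive elements of rank $n$ is canonically isomorphic to $\HH_n^{\tw}(k)$, and the symmetrized product is an isomorphism \textup{(\ref{PBW})}. For $k=\Q$ all of these maps respect mixed Hodge structures.
\end{theorem}
Over $\Q$ this includes Davison's conjecture. Since the twisted side has no torsion, one might expect (\ref{PBW}) to hold over $\Z$. Our main result is that this is true in genus one, and that in higher genus it fails at every prime not covered by Theorem \ref{thmA}.
\begin{theorem}
\label{thmB}
The group $\Ho^{\BM}_{\bullet}(\Mst_{g,n},\Z)$ has $p$-torsion if and only if $g\geq 2$ and $p\leq n$. If $\Lambda$ is a field or a subring of $\Q$, there is an isomorphism \textup{(\ref{PBW})} of graded $\Lambda$-modules if and only if $g=1$ or $n!$ is invertible in $\Lambda$.
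\end{theorem}
The torsion is explicit. For $g\geq 2$ we construct integral classes $\kappa_n\in\HH_n^{-2}(\Z)$. For $n\geq 2$ they vanish rationally, because of the Hodge type of the middle cohomology of the Higgs moduli space. Modulo $p$, however, $\kappa_p$ is detected by the fact that $\kappa_1^{\otimes p}$ is not a symmetrization.
\smallbreak
Two of our tools are adapted from earlier work. The coproduct is defined by separating the eigenvalues of an endomorphism, as is done over $\Q$ in \cite{D3,DHKSV}; see also \cite{KV}. The use of Bruhat cells and of the Springer action on a family of character varieties follows Mellit \cite{Me}, who treats generic monodromy. In Section \ref{link} we extend this comparison across the nongeneric locus.

\section{Vanishing Cycles with Arbitrary Coefficients}
\label{background}
We begin with the facts that we need about sheaves. Coefficients are in $\Lambda=\Z$ or in a field $k$, and all functors are derived. Cohomology of a quotient stack is computed, in any given range of degrees, on a finite dimensional approximation to the Borel construction, as in \cite[Sec.2]{D1}. For a holomorphic function $f$ on a manifold $X$, vanishing on its critical locus, put
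\[
\varphi_f=\big(R\Gamma_{\{\re f\leq 0\}}\Lambda_X\big)\big|_{f^{-1}(0)}.
\]
This complex is supported on the critical locus. The following facts hold with either choice of coefficients.
\begin{enumerate}
\item
\label{funct}
A map $h\colon X'\rightarrow X$ induces a pullback $\varphi_f\rightarrow h_*\varphi_{fh}$. If $h$ is proper, it also induces a Gysin map $h_*\varphi_{fh}\rightarrow\varphi_f[2\dim X-2\dim X']$. For a closed embedding, the two composites are the cup products with the class of $X'$ and with the Euler class of its normal bundle.
\item
\label{TS}
The cross product $\varphi_f\boxtimes\varphi_{f'}\rightarrow\varphi_{f\boxplus f'}$ is an isomorphism \cite{Ma}.
\item
\label{conic}
Let $\FF$ be a complex on a vector space that is conic for a linear action of $\mathbb{R}_{>0}$ with positive weights. On any open neighbourhood of $0$ that is stable under $(0,1]$, the cohomology of $\FF$ is its stalk at $0$, and the compactly supported cohomology is its costalk at $0$ \cite[Sec.3.7]{KS}.
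\item
\label{dimred}
If $s\colon Y\rightarrow E^*$ is holomorphic and $f(y,x)=\langle s(y),x\rangle$, the natural map $\Ho^{\bullet}_{s^{-1}(0)}(Y)\rightarrow\Ho^{\bullet}(Y\times E,\varphi_f)$ is an isomorphism.
\end{enumerate}
The last fact is dimensional reduction \cite{D2}. To see it for any $\Lambda$, note that $\varphi_f$ and $R\Gamma_{\{\re f\leq 0\}}\Lambda$ are conic along $E$ and agree on $Y\times\{0\}$, so they have the same direct image on $Y$. It remains to observe that $\{\re f>0\}$ is a bundle of half-spaces over $Y\setminus s^{-1}(0)$.
\smallbreak
We also record two elementary lemmas. The first is a form of the Atiyah--Bott lemma \cite[Sec.13]{AB}.
\begin{lemma}
\label{ABlemma}
Let $\C^*\subset L$ be a central subgroup acting trivially on an $L$-space $X$, and let $\FF$ be an $L/\C^*$-equivariant complex of $k$-sheaves. A homogeneous class $\alpha\in\Ho^{\bullet}(BL,k)$ with nonzero restriction to $B\C^*$ acts injectively on $M=\Ho^{\bullet}_L(X,\FF)$.
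\end{lemma}
\begin{proof}
The multiplication $L\times\C^*\rightarrow L$ induces a split injection $M\rightarrow M[u]$. It carries $\alpha$ to a polynomial in $u$ whose leading coefficient is a nonzero scalar.
\end{proof}
\begin{lemma}
\label{Fox}
Let $F$ be the free group on $a_1,b_1,\ldots,a_g,b_g$, let $\omega=\prod[a_i,b_i]$, and let $M$ be an $F$-module. As $c$ ranges over the $1$-cocycles $F\rightarrow M$, the element $c(\omega)$ ranges over $\sum_{\gamma\in F}(1-\gamma)M$.
\end{lemma}
\begin{proof}
Put $\omega_i=\prod_{j<i}[a_j,b_j]$, and let $a_i',b_i'$ be the conjugates of $a_i,b_i$ by $\omega_ia_ib_i$. By induction on $g$ these elements generate $F$. The values $c(a_i),c(b_i)$ are arbitrary, and
\[
c(\omega)=\sum_i\Big((1-b_i')\,\omega_i\,c(a_i)+(1-a_i'^{-1})\,\omega_ia_i\,c(b_i)\Big).\qedhere
\]
\end{proof}

\section{The Hopf Algebra Structure}
\label{hopf}
Write $G=\GL_n(\C)$, $Y_n=G^{2g}$ and $\Xst_n=[(Y_n\times\mathfrak{gl}_n)/G]$. Denote the last matrix by $x$, and consider the function $\tr(x(\mu-1))$. After changing free generators and multiplying $x$ by a word in them, this is the trace of $x(X_1\cdots X_{2g}-X_{2g}\cdots X_1)$. That is the potential of a brane tiling with one tile and with cut $\{x\}$, so we are in the setting of \cite{D1}. Lemma \ref{Fox}, applied to the adjoint module over an arbitrary commutative $\C$-algebra, shows that the critical scheme is defined by
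\begin{equation}
\label{crit}
\mu=1,\qquad [x,A_i]=[x,B_i]=0.
\end{equation}

Only a neighbourhood of this scheme matters. Given a bound $N$ on the ranks under discussion, we restrict to the open set where the eigenvalues of $\mu$ have arguments in $(-\pi/N,\pi/N)$. There we multiply $x$ by the invertible matrix $(\log\mu)/(\mu-1)$. This substitution is the identity where $\mu=1$, it respects block triangular forms, and it turns our function into
\[
f=\tr(x\log\mu).
\]
As $\tr\log\mu=0$, the complex $\varphi_f$ is invariant under $x\mapsto sx+c$ for $s>0$ and $c\in\C$.
\smallbreak
Let $S_n=\Sym^n\C$, let $\chi\colon\Xst_n\rightarrow S_n$ record the eigenvalues of $x$, and put $\GG_n=\chi_*\varphi_f[2gn^2]$. By fact (\ref{dimred}), $\Ho^{\bullet}(S_n,\GG_n)=\HH_n$ as modules over $\Ho_G^{\bullet}(Y_n)$. For $a+b=n$, let $\sigma\colon S_a\times S_b\rightarrow S_n$ be the sum map, and let $L\subset P\subset G$ be the block diagonal and block triangular subgroups. There are morphisms
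\[
m\colon\sigma_*(\GG_a\boxtimes\GG_b)\rightarrow\GG_n,\qquad \res\colon\GG_n\rightarrow\sigma_*(\GG_a\boxtimes\GG_b)[4gab].
\]
The first is the associative Hall product of \cite{KoS}: pull back to $[(P^{2g}\times\mathfrak{p})/P]$ and apply the Gysin map to $\Xst_n$. The second is pullback along the direct sum map, so it is coassociative and cocommutative. We write $u_1,\ldots,u_n$ for the Chern roots on $BG$, and $e=\prod_{i\leq a<j}(u_i-u_j)$.
\begin{proposition}
\label{factor}
On the open set $V\subset S_a\times S_b$ of pairs of disjoint divisors, $m$ induces an isomorphism $\GG_a\boxtimes\GG_b\cong\sigma^*\GG_n$. Its composite with $\res$ is multiplication by $e^{2g}$.
\end{proposition}
\begin{proof}
Let $\mathfrak{l}'$ be the set of block diagonal matrices whose blocks have disjoint spectra. Over $V$, the three stacks in the definition of $m$ are the quotients by $L$ of
\[
X^0=L^{2g}\times\mathfrak{l}'\ \subset\ X^+=P^{2g}\times\mathfrak{l}'\ \subset\ X=G^{2g}\times\mathfrak{l}'.
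\]
The normal bundle of $X^+$ has Euler class $e^{2g}$, which proves the second claim.

For a suitable central $\C^*\subset L$, the fixed and attracting sets in $X$ are $X^0$ and $X^+$. By (\ref{crit}), the critical scheme of $f$ on $X$ lies in $X^0$. So at each critical point the Hessian is nondegenerate on the normal space to $X^0$, which has weights $\pm1$. The $S^1$-equivariant holomorphic Morse lemma with parameters gives local coordinates in which $f=f|_{X^0}+\sum v_jv_j'$ and $X^+=\{v'=0\}$. The Thom class of $\{v'=0\}$ generates the vanishing cohomology of $\sum v_jv'_j$, so the first claim follows from fact (\ref{TS}).
\end{proof}
For the rest of this section the coefficients are in a field $k$.
\begin{proposition}
\label{Hopfprop}
$\HH(k)$ is a cocommutative Hopf algebra, with a coproduct satisfying $\res=e^{2g}\Delta_{a,b}$.
\end{proposition}
\begin{proof}
For $D\subset\C$ open, $\HH(D)=\bigoplus_n\Ho^{\bullet}(\Sym^nD,\GG_n)$ is an algebra, and restriction maps are homomorphisms. By fact (\ref{conic}), $\HH\cong\HH(D)$ when $D$ is a disc. Let $D_1,D_2$ be disjoint discs. By Proposition \ref{factor}, the product
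\[
\HH(D_1)\otimes\HH(D_2)\rightarrow\HH(D_1\sqcup D_2)
\]
is bijective, and its composite with $\res$ is $e^{2g}$, which is injective by Lemma \ref{ABlemma}. The product in the opposite order has the same composite with $\res$, up to the Koszul sign. So the two subalgebras supercommute, and the displayed map is an algebra isomorphism. Restriction to $D_1\sqcup D_2$ therefore defines a homomorphism $\Delta\colon\HH\rightarrow\HH\otimes\HH$ with $\res=e^{2g}\Delta_{a,b}$. It inherits coassociativity and cocommutativity from $\res$, by Lemma \ref{ABlemma} again. An antipode exists because $\HH_0=k$.
\end{proof}
The proof also shows that the coalgebra $\HH$ determines the cohomology sheaves of $\GG_n$. The stalk at $\sum n_i[c_i]$, for distinct $c_i$, is $\bigotimes\HH_{n_i}$, and the maps to nearby stalks are iterated coproducts.
\smallbreak
For a graded vector space $W$, let $\Gamma(W)=\bigoplus_s(W^{\otimes s})^{\Sg_s}$ be the coalgebra of symmetric tensors, with the Koszul sign rule and the deconcatenation coproduct. Let
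\[
\beta=\sum_{i<j}(u_i-u_j)^2=-c_2(\mathfrak{gl}_n),
\]
a class pulled back from $B\PGL_n(\C)$.
\begin{proposition}
\label{prim}
Assume that $n!\neq 0$ in $k$.
\begin{enumerate}
\item[(i)] The maps $\frac{1}{s!}m\colon(\Prim^{\otimes s})^{\Sg_s}\rightarrow\HH$ give an isomorphism of coalgebras $\Sym(\Prim)\cong\Gamma(\Prim)\cong\HH$ in ranks at most $n$.
\item[(ii)] $\Prim_n$ is the set of classes in $\HH_n$ killed by a power of $\beta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is the argument of Milnor and Moore \cite{MM}. The map respects coproducts and is injective on primitives, so it is injective. Given $0\neq\alpha\in\HH_n$, let $s$ be maximal such that the reduced $s$-fold coproduct $\alpha'$ of $\alpha$ is nonzero. Then $\alpha'\in(\Prim^{\otimes s})^{\Sg_s}$, and subtracting $\frac1{s!}m(\alpha')$ from $\alpha$ lowers $s$. This proves surjectivity.

For (ii), the restriction of $\beta$ to the centre of the first block of $L$ is $ab\,u^2\neq 0$. So $\beta$ is injective on $\HH_a\otimes\HH_b$ for $a,b>0$. A class killed by a power of $\beta$ is therefore killed by $\res$, and is primitive.

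Conversely let $\alpha$ be primitive, and let $T\subset G$ be the diagonal torus. The class of $L^{2g}\times\mathfrak{l}$ in $Y_n\times\mathfrak{gl}_n$ is $\pm e^{4g+2}$. By fact (\ref{funct}), the image of $\alpha$ in $T$-equivariant cohomology is killed by $\prod_{i\in I,j\notin I}(u_i-u_j)^{4g+2}$ for every nonempty proper subset $I\subset\{1,\ldots,n\}$. The common zeros of these polynomials satisfy $u_1=\cdots=u_n$, so the ideal they generate contains a power of $\beta$. Passage to $T$-equivariant cohomology is injective, so this power kills $\alpha$.
\end{proof}

\section{Primitive Classes and Twisted Character Varieties}
\label{link}
In this section $n!\neq 0$ in $k$. We connect the fibres of $\mu$ over $1$ and $\zeta$ by letting its eigenvalues vary. Let $B=TU\subset G$ be the upper triangular subgroup, let $Z=\mu^{-1}(B)$, and let $\rho\colon [Z/B]\rightarrow T$ be the diagonal part of $\mu$. Put $\KK=\rho_!k$, with cohomology sheaves $\KK^i$. For a set partition $\pi$ of $\{1,\ldots,n\}$, define the subtorus
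\[
T_{\pi}=\Big\{t\in T\ \Big|\ \prod_{i\in I}t_i=1\text{ for every block }I\text{ of }\pi\Big\}.
\]
The partition with one block gives $T'=T\cap\mathrm{SL}_n(\C)$, which supports $\KK$. We say that a complex is \textit{built from} certain sheaves if it is a finite iterated extension of their shifts. On stacks, such statements refer to each finite dimensional approximation.
\smallbreak
For $w=(w_1,\ldots,w_{2g})\in\Sg_n^{2g}$ let $Z_w=Z\cap\prod Bw_iB$, and let $\pi(w)$ be the partition into orbits of the group generated by the $w_i$. The next proposition is a version of the cell decompositions of Deodhar \cite{De} and Mellit \cite{Me}.
\begin{proposition}
\label{cells}
The complex $\rho_!k_{[Z_w/B]}$ is built from constant sheaves on cosets of tori $T_\pi$ such that $\pi(w)$ refines $\pi$.
\end{proposition}
\begin{proof}
An approximation to $[Z_w/B]$ is stratified by products of $Z_w$ with varieties, so we may ignore $B$. We may also pull back along affine space bundles, which only shifts the direct image. So we write the matrices of a handle as $A_i=v_1av_2$ and $B_i=v_3bv_4$, where the $v_j\in U$ are free and $a,b$ run through the prescribed cosets of $T$ in its normalizer. Their commutator is
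\[
v_1\,a\,(v_2v_3)\,b\,(v_4v_2^{-1})\,a^{-1}\,(v_1^{-1}v_4^{-1})\,b^{-1}\,v_3^{-1}.
\]
The first four unipotent factors are free coordinates on $U^4$. The last is absorbed into the next handle, and for the final handle it affects neither the condition $\mu\in B$ nor $\rho$.

Now move the $2g$ variables in $T$ to the far left, which only rescales the unipotent variables. The product becomes
\[
\psi(t)\,v_1n_1v_2n_2\cdots v_{4g}n_{4g},
\]
with free $v_j\in U$, fixed $n_j$ in the normalizer of $T$, and a homomorphism $\psi\colon T^{2g}\rightarrow T$. By Lemma \ref{Fox} applied to $\Z^n$, the image of $\psi$ on cocharacters is spanned by the coroots $\varepsilon_i-\varepsilon_j$ with $i,j$ in the same block of $\pi(w)$.

Choose reduced expressions for the $n_j$. After inserting more free variables from $U$, and moving constants in $T$ to the left, we may assume that each $n_j$ is the standard lift $\dot s$ of a simple reflection. We claim that the space of the first $j$ variables is stratified by pieces $\C^a\times(\C^*)^b$ on which
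\[
v_1n_1\cdots v_jn_j=v\,h\,v'.
\]
Here $v,v'$ are regular maps to $U$, and $h$ is a constant element of the normalizer times a product of coroots evaluated at the $\C^*$-coordinates. For the inductive step let $n_{j+1}=\dot s$, with simple root $\alpha$. Use $v'v_{j+1}=x_\alpha(c)v''$ as the next variable, where $x_\alpha$ is the root subgroup and $v''\in U\cap\dot sU\dot s^{-1}$. If $h(\alpha)>0$ or $c=0$, then $hx_\alpha(c)\dot s\in Uh\dot sU$. Otherwise a computation in $\mathrm{SL}_2$ gives $hx_\alpha(c)\dot s\in Uh\alpha^\vee(c)U$. This proves the claim.

The condition $\mu\in B$ selects some of the pieces. On the product of such a piece with $T^{2g}$, the map $\rho$ is the projection to the torus factor followed by a translate of a homomorphism. Its image on cocharacters is spanned by coroots, including those found above. It is thus the full cocharacter lattice of some $T_\pi$ with $\pi(w)$ refining $\pi$. So the homomorphism is a split surjection onto $T_\pi$, and the direct image is constant on a coset of $T_\pi$.
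\end{proof}
Next we recall the Springer action. The map $G\times^BB\rightarrow G\times_{T/\Sg_n}T$ is small and birational. The direct image of $k$ is therefore a shifted intersection complex, and is equivariant for the action of $\Sg_n$ on $T$. Pulling back along $\mu$ and pushing forward to $T$ makes $\KK$ equivariant, compatibly with its $\Ho_G^\bullet(Y_n)$-module structure.

The sign representation occurs in the cohomology of the Springer fibre of a unipotent element only when that element is the identity, and then once, in degree $n(n-1)$ \cite{BM}. This remains true over $k$, since the action is defined on the integral cohomology, which is free, and $n!$ is invertible. So for scalar $t\in T'$ we have
\begin{equation}
\label{springer}
(\KK^\bullet_t)^{\sgn}\cong\Ho_c^{\bullet-n(n-1)}\big([\mu^{-1}(t)/G],k\big),
\end{equation}
up to a Tate twist that does not depend on $t$.
\begin{proposition}
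\label{levi}
For each $\pi$ with at least two blocks there is a $\beta$-linear morphism $\KK\rightarrow\KK_\pi$ with the following properties. The constructible complex $\KK_\pi$ is supported on $T_\pi$, and $\beta$ is surjective on the cohomology of its stalks. The cone is built from constant sheaves on cosets of tori $T_{\pi'}$ with $\pi'\neq\pi$.
\end{proposition}
\begin{proof}
By equivariance we may assume that the blocks are intervals. Let $P=LU_P\supset B$ be the corresponding parabolic. The closed subset $Z_P=Z\cap P^{2g}$ is the union of the $Z_w$ for which $\pi(w)$ refines $\pi$. Put $\KK_\pi=\rho_!k_{[Z_P/B]}$. Proposition \ref{cells}, applied to the remaining $Z_w$, gives the claim about the cone.

On $Z_P$ each diagonal block of $\mu$ has determinant one, which gives the claim about the support. Finally $Z_P\cong(Z\cap L^{2g})\times U_P^{2g}$ as $T$-varieties over $T$. Up to shift, the stalks of $\KK_\pi$ are thus dual to the $T$-equivariant Borel--Moore homology of the fibres of $Z\cap L^{2g}$. The centre of $L$ acts trivially on these fibres, so $\beta$ is injective on this homology by Lemma \ref{ABlemma}.
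\end{proof}
\begin{proposition}
\label{lisse}
For $N>gn^2$, the graded sheaf $\PP=\KK^\bullet/\beta^N\KK^\bullet$ is a local system on $T'$ with unipotent monodromy. It is independent of $N$, and $\PP_\zeta=\KK^\bullet_\zeta$.
\end{proposition}
\begin{proof}
Suppose that $t'\in T'$ lies in no smaller $T_\pi$. Every tuple over $t'$ is irreducible, since $\mu$ has determinant one on each invariant subspace. So $B/\C^*$ acts freely on the fibre, and $\beta^N$ vanishes on it for dimension reasons. This applies to $t'=\zeta$.

Now let $t\in T'$ be arbitrary. Use $t\exp(\cdot)$ to identify a small neighbourhood of $t$ with a neighbourhood of $0$ in the Lie algebra $\mathfrak{t}'$. There $\KK$ is built from constant sheaves on the linear subspaces $\mathfrak{t}_\pi$. Choose $\xi\in\mathfrak{t}'$ very close to $0$, such that the distances $d_\pi$ from $\xi$ to the $\mathfrak{t}_\pi$ are distinct. Let $\Omega_d$ be the open ball of radius $d$ about $\xi$. Then $\Ho^\bullet(\Omega_d,\KK)$ is the stalk at $\xi$ for small $d$, is the stalk at $0$ for $d$ just above $|\xi|$, and changes only when $d$ crosses some $d_\pi$. Indeed, all three statements hold for constant sheaves on the $\mathfrak{t}_\pi$.

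For $\pi$ with at least two blocks and small $\epsilon>0$, define $M_\pi(\FF)$ by the triangle
\[
M_\pi(\FF)\rightarrow R\Gamma(\Omega_{d_\pi+\epsilon},\FF)\rightarrow R\Gamma(\Omega_{d_\pi-\epsilon},\FF).
\]
The functor $M_\pi$ kills the constant sheaf on $\mathfrak{t}_{\pi'}$ for $\pi'\neq\pi$, and the smaller ball misses the support of $\KK_\pi$. By Proposition \ref{levi}, the composite
\[
M_\pi(\KK)\rightarrow R\Gamma(\Omega_{d_\pi+\epsilon},\KK)\rightarrow R\Gamma(\Omega_{d_\pi+\epsilon},\KK_\pi)=M_\pi(\KK_\pi)
\]
is an isomorphism. So the triangle splits for $\FF=\KK$. Moreover $M_\pi(\KK)$ is the stalk of $\KK_\pi$ at the point of $\mathfrak{t}_\pi$ nearest to $\xi$.

It follows that $\KK^\bullet_t\rightarrow\KK^\bullet_{t\exp\xi}$ is surjective, and that $\beta$ is surjective on its kernel. Since $\beta^N$ kills the target, the kernel is exactly $\beta^N\KK_t^\bullet$. So every stalk of the constructible sheaf $\PP$ maps isomorphically to the nearby generic stalks. If $t''$ is any point near $t$, comparison with a generic point near $t''$ shows that $\PP_t\rightarrow\PP_{t''}$ is an isomorphism. Thus $\PP$ is a local system. By Proposition \ref{cells}, $\KK$ is built from constant sheaves on a dense Zariski open subset of $T'$, so the monodromy is unipotent.
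\end{proof}
\begin{proposition}
\label{compare}
There is a canonical isomorphism of $\Ho_G^\bullet(Y_n)$-modules
\[
\Prim_n^{\,i}\cong\Ho^{\BM}_{2(g-1)n^2-i}\big([\mu^{-1}(\zeta)/G],k\big).
\]
For $k=\Q$ it respects mixed Hodge structures, when both sides carry the same Tate twist.
\end{proposition}
\begin{proof}
By (\ref{springer}) and Propositions \ref{prim}(ii) and \ref{lisse}, the two sides are dual to $\PP_1^{\sgn}$ and $\PP_\zeta^{\sgn}$, with the same shift. Choose $\lambda\in\Q^n$ with sum zero and $\exp(2\pi\sqrt{-1}\lambda)=\zeta$. Let $\gamma_\lambda\colon\PP_1\rightarrow\PP_\zeta$ be the transport along $\exp(2\pi\sqrt{-1}s\lambda)$ for $0\leq s\leq1$. Let $\gamma_{n\lambda}$ be the monodromy along the cocharacter $n\lambda$. It has a unique unipotent $n$th root, and we set
\[
\Upsilon=\gamma_\lambda\circ\gamma_{n\lambda}^{-1/n}.
\]
Adding a cocharacter of $T'$ to $\lambda$ does not change $\Upsilon$. So $\Upsilon$ is independent of $\lambda$, and hence is $\Sg_n$-equivariant. It commutes with $\Ho_G^\bullet(Y_n)$, which acts by maps of local systems. Taking sign components gives the isomorphism.

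Let $k=\Q$. The constructions lift to mixed Hodge modules, on which there is a t-structure lifting the ordinary one \cite[Rem.4.6]{Sa}. Forming the cokernel of $\beta^N$ in its heart, we see from \cite[Thm.3.27]{Sa} that each $\PP^i$ is an admissible variation of mixed Hodge structure. Its pullback to $\C^*$ along $n\lambda$ is unipotent. Hain and Zucker \cite{HZ} show that such a variation is determined by its fibre at $1$ and its monodromy, so it is a nilpotent orbit. That is, transport from $1$ to $\exp(2\pi\sqrt{-1}s)$, composed with $\gamma_{n\lambda}^{-s}$, preserves both filtrations. For $s=1/n$ this is the rational map $\Upsilon$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thmA}]
The stack $[\mu^{-1}(\zeta)/G]$ is a $\C^*$-gerbe over $M_{g,n}^{\tw}$, and $c_1$ restricts to $nu$ on its fibres. By the Leray--Hirsch theorem its cohomology is $\Ho^\bullet(M^{\tw}_{g,n},k)[c_1]$. So Proposition \ref{compare} identifies $\Prim_n$ with $\HH^{\tw}_n(k)$, and Propositions \ref{Hopfprop} and \ref{prim}(i) give the other claims over $k$. Over $\Q$, the product is a morphism of mixed Hodge structures \cite{D1}, and $\Prim_n$ is a substructure by Proposition \ref{prim}(ii). So the coalgebra isomorphism in Proposition \ref{prim}(i) respects mixed Hodge structures, and therefore so does $\Delta$.
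\end{proof}
Since $\Ho^\bullet(M^{\tw}_{g,n},\Z)$ is torsion-free, Theorem \ref{thmA} shows that for $p>n$ the spaces $\HH_n(\Fp)$ and $\HH_n(\Q)$ have the same dimension in each degree. By the universal coefficient theorem,
\begin{equation}
\label{notorsion}
\HH_n(\Z)\text{ has no $p$-torsion if }p>n.
\end{equation}

\section{Torsion Classes in Higher Genus}
\label{torsion}
We detect torsion by means of a second algebra. Put $\RR_n=\Ho_c^\bullet(S_n,\GG_n)$. Since $\sigma$ is finite, $m$ and $\res$ act on $\RR=\bigoplus\RR_n$. By fact (\ref{conic}), $\RR_n$ is the cohomology of $\varphi_f$ with supports where $x$ is nilpotent, so $\RR$ is an analogue of the loop-nilpotent Hall algebra of \cite{JN}. By the same fact, each class in $\RR_n$ can be represented with support in $\Sym^nD$, for any disc $D$.
\smallbreak
Let $\delta_n\subset S_n$ be the small diagonal and $S_n^\circ$ its complement. We have $S_n=\C\times\bar S_n$, where $\bar S_n$ consists of the divisors with sum zero, and $\GG_n$ is pulled back from a conic complex on $\bar S_n$. Hence $\RR_n^{i+2}=\Ho^i_{\delta_n}(S_n,\GG_n)$, and there is an exact sequence of $\Ho^\bullet_G(Y_n)$-modules
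\begin{equation}
\label{LES}
\cdots\rightarrow\Ho^{i-1}(S_n^\circ,\GG_n)\xrightarrow{\ \partial\ }\RR_n^{i+2}\xrightarrow{\ \iota\ }\HH_n^i\rightarrow\Ho^i(S_n^\circ,\GG_n)\rightarrow\cdots.
\end{equation}
The map $\iota$ integrates along $\C$ and takes the stalk at the origin of $\bar S_n$. It therefore kills classes with compact support in $S_n^\circ$, and in particular all products of classes of positive rank. Over a field its image is primitive, because the reduced coproduct factors through restriction to $S_n^\circ$.
\smallbreak
Take coefficients in a field, and let $\lambda=(\lambda_1,\ldots,\lambda_l)$ be a composition of $n$ with positive parts. Let $\res_\lambda$ be the iterated restriction, and let $e_\lambda$ be the product of the $u_i-u_j$ with $i<j$ in different blocks. Put
\[
\Theta_\lambda=\iota^{\otimes l}\circ\res_\lambda\colon\RR_n\rightarrow\HH_{\lambda_1}\otimes\cdots\otimes\HH_{\lambda_l}.
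\]
By Lemma \ref{ABlemma}, $e_\lambda$ acts injectively on the target.
\begin{lemma}
\label{triangular}
Let $r_1,\ldots,r_s\in\RR$ be homogeneous, with positive ranks adding up to $n$. If $s>l$ then $\Theta_\lambda(r_1\cdots r_s)=0$. If $s=l$ then
\[
\Theta_\lambda(r_1\cdots r_s)=e_\lambda^{2g}\sum_w\pm\,\iota r_{w(1)}\otimes\cdots\otimes\iota r_{w(s)},
\]
with Koszul signs, summed over the $w\in\Sg_s$ such that each $r_{w(i)}$ has rank $\lambda_i$.
\end{lemma}
\begin{proof}
Represent the $r_j$ over disjoint discs $D_j$. Then $\res_\lambda(r_1\cdots r_s)$ is a sum of terms indexed by matrices $(n_{ij})$, where $n_{ij}$ is the degree of the $i$th divisor in $D_j$. If the $i$th row has two nonzero entries, the $i$th copy of $\iota$ kills the term. This accounts for all terms if $s>l$. If $s=l$, the remaining matrices correspond to the permutations $w$, and Proposition \ref{factor} evaluates their contributions.
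\end{proof}
Now take $k=\Fp$, and fix an ordered homogeneous basis of $\bigoplus_{j<p}\Prim_j$. A \textit{word} is a nondecreasing sequence $J=(z_1,\ldots,z_s)$ of basis elements with $s\geq2$. We write $|J|$ for its total degree, $z_J=z_1\cdots z_s$ for its product, and $\Sg_J\subset\Sg_s$ for its stabilizer. The Koszul rule gives a character $\epsilon_J\colon\Sg_J\rightarrow k^\times$, and we call $J$ \textit{admissible} if $\epsilon_J$ is trivial. If lifts $r_i$ of the $z_i$ along $\iota$ have been chosen, we put $r_J=r_1\cdots r_s$. Lemma \ref{triangular} has the following consequence.
\begin{itemize}
\item[$(*)$] Let $r=\sum b_Jr_J$ be a sum over admissible words of rank $n$. Suppose that the least length of a word with $b_J\neq0$ is $s<p$. Then $\Theta_\lambda(r)\neq0$ for some $\lambda$ of length $s$.
\end{itemize}
Indeed, let $\lambda$ be the sequence of ranks of such a word $J$. After cancelling $e_\lambda^{2g}$, the coefficient of $z_1\otimes\cdots\otimes z_s$ is $|\Sg_J|\,b_J\neq0$.
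\begin{proposition}
\label{kernel}
With coefficients in $\Fp$, the map $\iota\colon\RR_n\rightarrow\Prim_n$ is surjective for $n<p$. The kernel of $\iota\colon\RR_p^0\rightarrow\HH_p^{-2}$ is spanned by products $r_J$ with $J$ admissible.
\end{proposition}
\begin{proof}
For $n=1$ the map $\iota$ is bijective. Let $2\leq n\leq p$, and assume that the basis elements of rank less than $n$ have been lifted. For a word $J$ of rank $n$, define $q_J\colon\C^s\rightarrow S_n$ by $(c_i)\mapsto\sum\operatorname{rank}(z_i)[c_i]$. Only ranks less than $p$ occur in the stalks over $S_n^\circ$. By Proposition \ref{prim}(i), the total cohomology sheaf of $\GG_n$ on $S_n^\circ$ is therefore
\[
\bigoplus_J\FF_J[-|J|],\qquad\FF_J=(q_{J*}k\otimes\epsilon_J)^{\Sg_J}.
\]

We compute the $E_2$ page of the spectral sequence for $\Ho^\bullet(S_n^\circ,\GG_n)$. The space $q_J^{-1}(S_n^\circ)$ is homotopy equivalent to a sphere of dimension $2s-3$, on whose cohomology $\Sg_J$ acts trivially. Its quotient by the reflection group $\Sg_J$ has the same homotopy type. So for admissible $J$, the cohomology of $\FF_J$ is $k$ in degrees $0$ and $2s-3$. The trace $q_{J*}k\rightarrow\FF_J$ induces multiplication by $|\Sg_J|$ in degree $0$ and an isomorphism in degree $2s-3$. For inadmissible $J$ with $p\nmid|\Sg_J|$, the cohomology vanishes.

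The order $|\Sg_J|$ is divisible by $p$ only when $n=p$ and $J=(z,\ldots,z)$. If this word is admissible, its class in $\Ho^0$ has total degree $p|z|$, which is even. Otherwise $p$ and $|z|$ are odd. The stabilizers in $\Sg_p$ of points of the sphere have order prime to $p$, so the cohomology of $\FF_J$ is $\Ho^\bullet_{\Sg_p}(S^{2p-3},\sgn)$. This embeds in the part of the cohomology of the lens space $S^{2p-3}/(\Z/p)$ on which $\Fp^\times$ acts by the quadratic character. The action in degrees $2j-1$ and $2j$ is by the $j$th power of a faithful character, so only the degrees $p-2$ and $p-1$ occur. The total degrees are then congruent to $-2$ or $-1$ modulo $p$. Thus none of the classes considered in this paragraph has total degree $-3$.

A lift $r_i$ is a morphism to $\GG[|z_i|]$ from the constant sheaf on the small diagonal. Multiplying these gives
\[
\Phi=\sum\Phi_J\colon\bigoplus_{J\text{ admissible}}q_{J*}k[-|J|]\rightarrow\GG_n.
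\]
On cohomology sheaves over $S_n^\circ$, the map $\Phi_J$ is the trace to $\FF_J$ plus maps to summands indexed by shorter words. By the computations above, $\Phi$ is surjective on $E_2$ in every total degree if $n<p$, and in total degree $-3$ if $n=p$. The spectral sequence of its source degenerates, so $\Phi$ is surjective on cohomology over $S_n^\circ$ in these degrees.

The two classes of the sphere for $J$ map to $z_J|_{S_n^\circ}$ and to a class $\xi_J$. The boundary of the top class generates $\Ho_c^{2s}(\C^s)$, so $\partial\xi_J=r_J$. As $\partial$ kills $z_J|_{S_n^\circ}$, the sequence (\ref{LES}) gives the claim for $n=p$.

Finally let $n<p$ and $z\in\Prim_n$. Over $S_n^\circ$ write $z=\sum a_Jz_J+\sum b_J\xi_J$. Applying $\partial$ gives $\sum b_Jr_J=0$, so all $b_J$ vanish by $(*)$. Then $z-\sum a_Jz_J$ lies in the image of $\iota$. Hence $\sum a_Jz_J$ is primitive, and so it is zero by Proposition \ref{prim}(i).
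\end{proof}

For the rest of this section let $g\geq 2$. We define the classes $\kappa_n$, with integer coefficients. The locus $\{x=0\}\subset\Xst_n$ is contained in $f^{-1}(0)$ and lies over a single point of $S_n$. Its Thom class therefore gives an element $\theta_n\in\RR_n^{(2-2g)n^2}$. Let
\[
\nu_n\in\Ho^{n^2}_{\mathrm{U}(n)}(\mathrm{U}(n))=\Ho_G^{n^2}(G)
\]
be the equivariant class of the identity element of the unitary group, for the conjugation action. Let $\tau_n\in\Ho_G^\bullet(Y_n)$ be the product of the pullbacks of $\nu_n$ along the $2g-2$ matrices $A_1,\ldots,A_g,B_3,\ldots,B_g$. We set
\[
\kappa_n=\iota(\tau_n\theta_n)\in\HH_n^{-2}(\Z).
\]
By the excess intersection formula, restriction to block diagonal matrices sends $\theta_n$ to $\pm e_\lambda^2\bigotimes\theta_{\lambda_i}$ and $\nu_n$ to $\pm e_\lambda\bigotimes\nu_{\lambda_i}$. So over any field
\begin{equation}
\label{grouplike}
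\Theta_\lambda(\tau_n\theta_n)=\pm e_\lambda^{2g}\,\kappa_{\lambda_1}\otimes\cdots\otimes\kappa_{\lambda_l}.
\end{equation}
Up to shift, $\HH_1=\Ho^\bullet((\C^*)^{2g})[u]$, and $\kappa_1$ is a product of $2g-2$ distinct basis elements of $\Ho^1$. In particular $\kappa_1$ is nonzero modulo every prime.
\begin{proposition}
\label{rational}
For $n\geq2$ the class $\kappa_n$ is torsion.
\end{proposition}
\begin{proof}
Work over $\Q$. Since $\iota\theta_n$ is primitive, by Proposition \ref{compare} it suffices to show that $\tau_n$ vanishes on $[\mu^{-1}(\zeta)/G]$.

Let $\mathcal{E}$ be the universal bundle on $[G/G]\times S^1$. Let $\psi_1$ be the integral over $S^1$ of $c_1(\mathcal{E})$. For $j\geq2$ let $\psi_j$ be the integral of the degree $2j$ part of $\mathrm{ch}(\mathcal{E})\exp(-c_1(\mathcal{E})/n)$, which is a characteristic class of $\mathbb{P}(\mathcal{E})$. The ring $\Ho_G^\bullet(G)$ embeds in $\Ho_T^\bullet(T)$, which is the exterior algebra over $\Q[u_1,\ldots,u_n]$ on classes $y_1,\ldots,y_n$ of degree one. There $\psi_1=\sum y_i$, and modulo $\psi_1$ the class $\psi_j$ is a nonzero multiple of $\sum(u_i-c_1/n)^{j-1}y_i$. So $\psi_1\cdots\psi_n$ is a nonzero multiple of
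\[
\prod_{i<j}(u_i-u_j)\,y_1\cdots y_n=\pm\nu_n.
\]

Let $M'\subset M^{\tw}_{g,n}$ be the locus where all $2g$ matrices have determinant one. It has dimension $d=(2g-2)(n^2-1)$. The universal projective bundle on $M'\times\Sigma$ gives classes $\psi_j(\gamma)$ for $j\geq2$, linear in $\gamma\in\Ho_1(\Sigma,\C)$. Consider the polynomial map
\[
\Pi(\gamma_1,\ldots,\gamma_{2g-2})=\prod_{i=1}^{2g-2}\prod_{j=2}^n\psi_j(\gamma_i)\in\Ho^d(M',\C).
\]
Pullback along the finite covering $M'\times(\C^*)^{2g}\rightarrow M^{\tw}_{g,n}$ is injective. So it is enough to show that $\Pi(a_1,\ldots,a_g,b_3,\ldots,b_g)=0$ for the standard symplectic basis $a_i,b_i$. By the action of the mapping class group, the zero set of $\Pi$ is stable under $\mathrm{Sp}_{2g}(\Z)$. It is then stable under $\mathrm{Sp}_{2g}(\C)$, by Zariski density. We may therefore use any complex symplectic basis.

Give $\Sigma$ a complex structure. Choose the $a_i$ in one summand of the Hodge decomposition of $\Ho_1(\Sigma,\C)$ and the $b_i$ in the other. Nonabelian Hodge theory identifies $M'$ with the moduli space of stable trace-free Higgs bundles with fixed determinant, compatibly with the universal projective bundles \cite{Si}, \cite[Sec.5]{HT}. For the Hodge structure of this moduli space, the classes $\psi_j(a_i)$ and $\psi_j(b_i)$ have types $(j-1,j)$ and $(j,j-1)$, in one order or the other. There are two more $a_i$ than $b_i$ in our product, so it has a type $(d',d'')$ with $|d'-d''|=2(n-1)\neq0$. On the other hand, the moduli space retracts onto the nilpotent cone, which is projective of dimension $d/2$ \cite{La}. So all of $\Ho^d$ has type $(d/2,d/2)$, and the product vanishes.
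\end{proof}
\begin{proposition}
\label{modp}
For every prime $p$, the class $\kappa_p$ is nonzero in $\HH_p(\Fp)$. The group $\HH_n(\Z)$ has $p$-torsion for all $n\geq p$.
\end{proposition}
\begin{proof}
Work over $\Fp$. By Proposition \ref{rational} and (\ref{notorsion}), $\kappa_j=0$ for $1<j<p$. Suppose that $\kappa_p=0$ as well. Proposition \ref{kernel} then gives $\tau_p\theta_p=\sum b_Jr_J$. By (\ref{grouplike}), $\Theta_\lambda$ kills this class whenever $\lambda$ has length less than $p$. By $(*)$, only words of length $p$ occur in the sum.

Apply $\Theta_\lambda$ with $\lambda=(1,\ldots,1)$ and cancel $e_\lambda^{2g}$. We obtain
\[
\kappa_1^{\otimes p}=\sum_{w\in\Sg_p}w\cdot\eta\qquad\text{for some }\eta\in\HH_1^{\otimes p}.
\]
Choose a linear form $\ell$ on $\HH_1$, supported in degree $-2$, with $\ell(\kappa_1)=1$. As this degree is even, $\ell^{\otimes p}$ is $\Sg_p$-invariant. Applying it gives $1=p!\,\ell^{\otimes p}(\eta)=0$, a contradiction.

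For $n\geq p$, choose $z_1,\ldots,z_{n-p}\in\HH_1(\Z)$ that are homogeneous and linearly independent modulo $p$. The integral class $\kappa_pz_1\cdots z_{n-p}$ is torsion. Modulo $p$ its factors are primitive, so the component of its iterated coproduct in ranks $(p,1,\ldots,1)$ is
\[
\kappa_p\otimes\sum_{w}\pm z_{w(1)}\otimes\cdots\otimes z_{w(n-p)}\neq0.
\]
Its order is therefore divisible by $p$.
\end{proof}

\section{The Case of Genus One}
\label{genusone}
We first treat the stack $\mathfrak{C}_n$ of commuting pairs $(x,y)$ of $n\times n$ matrices, with coefficients in $k=\Fp$. Let $\GG'_n$ be the direct image of its dualizing complex under the map $\chi$ recording the eigenvalues of $x$. It is invariant under $x\mapsto sx+c$. Since $y$ preserves the generalized eigenspaces of $x$, direct sum identifies $\GG'_a\boxtimes\GG'_b$ with $\sigma^*\GG'_n$ over $V$.

Restriction to two disjoint discs makes $\HH'=\bigoplus\Ho^\bullet(S_n,\GG'_n)$ a cocommutative coalgebra, which determines the cohomology sheaves of the $\GG'_n$. Extension by zero from two disjoint discs makes $\RR'=\bigoplus\Ho_c^\bullet(S_n,\GG'_n)$ a commutative algebra. As before we have the sequence (\ref{LES}), and $\iota$ kills products.
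\begin{proposition}
\label{polynomial}
$\RR'$ is a polynomial algebra, with one generator of rank $j$ and degree $2i$ for each $j\geq1$ and $i\geq0$.
\end{proposition}
\begin{proof}
By fact (\ref{conic}), $\RR'_n$ is the Borel--Moore homology of the substack where $x$ is nilpotent. The stratum on which $x$ has $m_j$ Jordan blocks of size $j$ is the quotient of the Lie algebra of its centralizer by the centralizer. This is smooth of dimension zero, with the cohomology of $\prod B\GL_{m_j}$. All these groups are even, so the long exact sequences of the stratification are short exact. By Euler's identity, the Hilbert series of $\RR'$ is $\prod_{j\geq1,i\geq0}(1-q^jt^{2i})^{-1}$, where $q$ records the rank. It remains to show that $\RR'$ is polynomial.

Restricting the eigenvalues of $y$ to two disjoint discs defines a coproduct on $\RR'$. This restriction commutes with extension by zero in the eigenvalues of $x$, so $\RR'$ is a commutative Hopf algebra. By Borel's theorem \cite[Thm.7.11]{MM}, it is a tensor product of polynomial and truncated polynomial algebras. So it suffices to show that the $p$th power map is injective. Let $\reg\colon\RR'_n\rightarrow k[u]$ be restriction to the open stratum, where $x$ has one Jordan block. We need two properties of this map.

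First, $\reg$ is injective on primitives. Let $r\neq0$ satisfy $\reg(r)=0$, and choose an open stratum in a minimal closed union of strata supporting $r$. This stratum has at least two Jordan blocks, and $r$ gives a nonzero class in its cohomology $\Ho^\bullet(\prod B\GL_{m_j})$. Divide the blocks into two nonempty sets. On the corresponding product of strata, the coproduct of $r$ is the restriction of that class to a Levi subgroup. This is nonzero, so $r$ is not primitive.

Second, $\reg$ is multiplicative. The construction of the product also applies to the open substacks where $x$ is cyclic. It gives a map $\Z[u_1,u_2]\rightarrow\Z[u]$ for ranks $a$ and $b$, which we may compute over $\Q$. These substacks are smooth over $S_n$, and on both sides $1$ is the pullback of the class of a point, so $1\mapsto1$. The map is linear over $c_1$, which is $au_1+bu_2$ on the left and $nu$ on the right. It kills the positive powers of $u_1-u_2$, since they come from the same construction for $\PGL_n$, whose target is $\Q$ in degree zero. So the map sets $u_1=u_2=u$.

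If some nonzero homogeneous $r$ has $r^p=0$, choose one of minimal rank. The $p$th power map is injective on tensor products of lower ranks, so $r$ is primitive. But then $\reg(r^p)=\reg(r)^p\neq0$.
\end{proof}
Let $W$ have one basis element of rank $j$ and degree $2i-2$ for each $j\geq1$ and $i\geq0$. We use the notation of Section \ref{torsion} for words in this basis. All of them are admissible.
\begin{proposition}
\label{divided}
There is an isomorphism of coalgebras $\HH'\cong\Gamma(W)$.
\end{proposition}
\begin{proof}
This is clear in rank one. Assume it in ranks less than $n$. The total cohomology sheaf of $\GG'_n$ on $S_n^\circ$ is then $\bigoplus\FF_J[-|J|]$. Each word of length $s$ contributes two classes to the $E_2$ page for $\Ho^\bullet(S_n^\circ,\GG'_n)$: a section, of even degree $|J|$, and a class of odd total degree $|J|+2s-3$.

The image of $\partial$ contains the decomposable elements of $\RR'_n$. By Proposition \ref{polynomial}, these have a basis with one element of degree $|J|+2s$ for each $J$. Comparing dimensions, we see that all the odd classes survive, and that $\partial$ maps them isomorphically onto the decomposables. So the spectral sequence degenerates. Since $\RR'_n$ is even, (\ref{LES}) becomes
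\[
0\rightarrow W_n\rightarrow\HH'_n\rightarrow\bigoplus_J\Ho^0(S_n^\circ,\FF_J)\rightarrow0.
\]
The first term is primitive. A lift of the section indexed by $J$ has the same reduced coproduct as the corresponding symmetric tensor. So the isomorphism extends to rank $n$.
\end{proof}
\begin{proposition}
\label{torus}
For $g=1$, the groups $\HH_n(\Z)$ are torsion-free.
\end{proposition}
\begin{proof}
Let $E=\C/(\Z+\sqrt{-1}\Z)$, and map $(\C^*)^2=\C^2/\Z^2$ to $E$ by $(s,t)\mapsto s+\sqrt{-1}t$. Taking the joint spectrum of a commuting pair gives a map $\Mst_{1,n}\rightarrow\Sym^nE$. The coordinates $x=s+\sqrt{-1}t$ and $y=t$ identify the preimage in $(\C^*)^2$ of a small disc $D\subset E$ with $D\times\C$. By holomorphic functional calculus, they identify the parts of $\Mst_{1,n}$ and $\mathfrak{C}_n$ over $\Sym^nD$. Two such identifications differ by a translation of $(x,y)$, which acts trivially on $\HH'$.

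By Proposition \ref{divided}, the direct image on $\Sym^nE$ of the dualizing complex of $\Mst_{1,n}$ therefore has total cohomology sheaf $\bigoplus_J(q_{J*}k_{E^s})^{\Sg_J}[-|J|]$, where we now allow $s=1$. The space $E^s/\Sg_J$ is a product of symmetric powers of $E$. These are projective bundles over $E$, so their cohomology is torsion-free. The Leray spectral sequence gives, in each degree,
\[
\dim\HH_n(\Fp)\leq\dim\Sym\big(W\otimes\Ho^\bullet(E)\big)_n.
\]
Now $M_{1,j}^{\tw}\cong(\C^*)^2$ for all $j$ \cite[Thm.2.2.17]{HRV}, so $W\otimes\Ho^\bullet(E)$ and $\HH^{\tw}$ have the same graded dimensions. By Theorem \ref{thmA} the right hand side is $\dim\HH_n(\Q)$. So there is no $p$-torsion, for any $p$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thmB}]
The first statement is the combination of (\ref{notorsion}) with Propositions \ref{modp} and \ref{torus}. For the second, the left hand side of (\ref{PBW}) is always a free $\Lambda$-module, and by Theorem \ref{thmA} it has the graded dimension of $\HH_n(\Q)$. By the universal coefficient theorem, the same is true of the right hand side if and only if every torsion prime of $\HH_n(\Z)$ is invertible in $\Lambda$.
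\end{proof}

\section{Concluding remarks and open questions}
For $g\geq 2$, Theorem \ref{thmB} shows that the denominators in the symmetrized Hall product reflect the topology of the character stack. No other choice of map can remove them, and the obstruction is already present in rank two. The torsion primes are those dividing the order of the Weyl group. Gritschacher and Hone \cite{GH} find the same primes in the nonequivariant cohomology of spaces of commuting elements, whereas Proposition \ref{torus} shows that the Borel--Moore homology of the stack of commuting pairs has no torsion.
\smallbreak
We have determined the torsion primes, but not the torsion subgroup. The size of this subgroup, and the structure of the Hopf algebra $\HH(\Fp)$ in ranks $n\geq p$, are left open. One can also replace $\zeta$ by $\zeta^d$. The resulting stack has torsion-free rigidification when $d$ is prime to $n$, and Theorem \ref{thmB} treats $d=0$. This suggests asking whether, for $g\geq 2$, its Borel--Moore homology has $p$-torsion exactly when $p\leq\gcd(n,d)$.

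\begin{thebibliography}{99}
\bibitem{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).
\bibitem{BM} W. Borho and R. MacPherson, \emph{Repr\'esentations des groupes de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes}, C. R. Acad. Sci. Paris \textbf{292} (1981).
\bibitem{D1} B. Davison, \emph{Cohomological Hall algebras and character varieties}, arXiv:1504.00352.
\bibitem{D2} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. \textbf{68} (2017).
\bibitem{D3} B. Davison, \emph{Affine BPS algebras, W algebras, and the cohomological Hall algebra of $\mathbb{A}^2$}, arXiv:2209.05971.
\bibitem{D4} B. Davison, \emph{Nonabelian Hodge theory for stacks and a stacky P=W conjecture}, Adv. Math. \textbf{415} (2023).
\bibitem{D5} B. Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.
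\bibitem{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann and E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.
\bibitem{DHS} B. Davison, L. Hennecart and S. Schlegel Mejia, \emph{BPS Lie algebras for totally negative 2-Calabi--Yau categories and nonabelian Hodge theory for stacks}, arXiv:2212.07668.
\bibitem{DM} B. Davison and S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. \textbf{221} (2020).
\bibitem{De} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. \textbf{79} (1985).
\bibitem{GH} S. Gritschacher and C. Hone, \emph{Torsion primes for spaces of commuting elements in Lie groups}, arXiv:2608.21191.
\bibitem{GS} M. Groechenig and S. Shen, \emph{Complex K-theory of moduli spaces of Higgs bundles}, arXiv:2212.10695.
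\bibitem{HZ} R. Hain and S. Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. \textbf{88} (1987).
\bibitem{HRV} T. Hausel and F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008).
\bibitem{HT} T. Hausel and M. Thaddeus, \emph{Generators for the cohomology ring of the moduli space of rank 2 Higgs bundles}, Proc. London Math. Soc. \textbf{88} (2004).
\bibitem{HJ} L. Hennecart and S. Jindal, \emph{Degenerations of CoHAs of 2-Calabi--Yau categories}, arXiv:2602.18102.
\bibitem{JN} S. Jindal and A. Negu\c{t}, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.
\bibitem{KV} M. Kapranov and E. Vasserot, \emph{The cohomological Hall algebra of a surface and factorization cohomology}, arXiv:1901.07641.
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{KK} T. Kinjo and N. Koseki, \emph{Cohomological $\chi$-independence for Higgs bundles and Gopakumar--Vafa invariants}, arXiv:2112.10053.
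\bibitem{KoS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).
\bibitem{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988).
\bibitem{Ma} D. Massey, \emph{The Sebastiani--Thom isomorphism in the derived category}, Compositio Math. \textbf{125} (2001).
\bibitem{Me} A. Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965).
\bibitem{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).
\bibitem{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994).
\end{thebibliography}
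\end{document}
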